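\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}

\title{Typical periodic optimization and Lipschitz sub-actions\\ for almost every periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a uniformly hyperbolic map, a typical Lipschitz observable is minimized by a periodic orbit. We prove the same for Sinai billiards with round scatterers and finite horizon, although the collision map is discontinuous, has unbounded derivative and has no shadowing property. For all radii outside a set of Hausdorff dimension zero, an open dense set of Lipschitz, or H\"older, observables has a unique minimizing measure, carried by a periodic orbit without grazing collision. In the Lipschitz case these observables also admit a Lipschitz sub-action on the whole phase space. The proof rests on a closing lemma for all ergodic measures, including those with an infinite Lyapunov exponent, and on the fact that an invariant set of box dimension zero cannot graze.
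\end{abstract}

\section{Introduction and main results}

A periodic Lorentz gas is given by a lattice $\Gamma\subset\R^2$, distinct centres $c_1,\dots,c_N\in\R^2/\Gamma$ and weights $r_1,\dots,r_N>0$. For $t>0$ we place a disc of radius $tr_i$ at every lift of $c_i$. Let $I$ be the open interval of those $t$ for which the closed discs are pairwise disjoint and every line meets an open disc (finite horizon). We assume throughout:
\begin{quote}
(G) three distinct lifted centres are aligned only if they are lifts of the same $c_i$.
\end{quote}
This is automatic for $N=1$ and holds for almost every choice of centres. The basic example is the triangular lattice of unit spacing, with $N=r_1=1$ and $I=(\sqrt3/4,1/2)$. For background see Chernov and Markarian \cite{CM}.

\begin{definition}
Let $t\in I$ and $n(\theta)=(\cos\theta,\sin\theta)$. Let
\[
M=\{1,\dots,N\}\times(\R/2\pi\Z)\times[-\pi/2,\pi/2],
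\]
with its product distance $d$.
\begin{enumerate}
\item A \emph{trajectory} is a bi-infinite polygonal line that avoids the open discs and reflects specularly at its vertices $q_j\in\partial D_j$, where the $D_j$ are discs. A point of tangency may or may not be counted as a vertex. The vertex $q_j$ gives a point $x_j=(i,\theta_j,\psi_j)\in M$, where $n(\theta_j)$ is the outward normal and $n(\theta_j+\psi_j)$ the outgoing velocity. Trajectories modulo $\Gamma$ form a compact space $\Omega_t$, with shift $T$.
\item The \emph{$j$-th symbol} of a trajectory is the pair $(D_j,D_{j+1})$ modulo $\Gamma$. Symbols belong to a finite alphabet $\A$ and form the \emph{word} of the trajectory.
\item The \emph{clearance} $\sigma(x)$ is the minimum of $\cos\psi_0$, $\cos\psi_1$ and the distance from the flight $[q_0,q_1]$ to the discs other than $D_0,D_1$. A trajectory is \emph{nonsingular} if $\sigma(T^jx)>0$ for all $j$. It is then determined by $x_0$, and is an orbit of the usual collision map.
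\end{enumerate}
\end{definition}

We regard a function $\phi$ on $M$ as the function $x\mapsto\phi(x_0)$ on $\Omega_t$, and write $S_n\phi$ for its Birkhoff sums. For $0<\alpha\le1$, $C^\alpha(M)$ is the Banach space of $\alpha$-H\"older functions. For $\alpha=1$ this means Lipschitz.

\begin{definition}
Let $\phi\in C^\alpha(M)$.
\begin{enumerate}
\item The \emph{ergodic minimizing value} $\bar\phi$ is the minimum of $\nu(\phi)=\int\phi\,d\nu$ over the invariant probabilities $\nu$ on $\Omega_t$. A measure that attains it is \emph{minimizing}.
\item The observable $\phi$ is \emph{locked} if one nonsingular periodic orbit carries the unique minimizing measure of every observable near $\phi$ in $C^\alpha(M)$.
\item A \emph{sub-action} is a function $u:M\to\R$ such that $\phi(x_0)-\bar\phi\ge u(x_1)-u(x_0)$ for all $x\in\Omega_t$.
\end{enumerate}
\end{definition}

We prove the following theorem.

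\begin{theorem}\label{main}
There is a set $E\subset I$ of Hausdorff dimension zero such that, for every $t\in I\setminus E$:
\begin{enumerate}
\item for every $\alpha\in(0,1]$, the locked observables form an open dense subset of $C^\alpha(M)$;
\item for $\alpha=1$, every locked observable has a Lipschitz sub-action on $M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $t\in I\setminus E$, and let $\phi$ be a continuous observable whose Birkhoff sums on all nonsingular periodic orbits are nonnegative. Then $\bar\phi\ge0$. If moreover $\phi$ is a locked Lipschitz observable, then $\phi\ge u\circ T-u$ for some Lipschitz function $u$ on $M$.
\end{corollary}

Hunt and Ott \cite{HO} conjectured that the optimal orbits of a chaotic system are typically periodic. The topological form of this conjecture, due to Yuan and Hunt \cite{YH}, was proved by Contreras \cite{Co} for expanding maps and by Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} for uniformly hyperbolic maps. Hao, Koval and Li \cite{HKL} obtained prevalence for subshifts of finite type. The proofs in \cite{Co,HLMXZ} use shadowing and a regular sub-action. Lipschitz sub-actions near locally maximal hyperbolic sets are constructed by Su, Thieullen and Yu \cite{STY}; see also Bousch \cite{Bo}.

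For discontinuous maps, the closest earlier result is that of Hao, Huang, Jenkinson and Li \cite{HHJL}, who treat almost every $\beta$-transformation. Huang, Jenkinson, Xu and Zhang \cite{HJXZ} show that the exceptional $\beta$ are dense and have dimension zero. In that setting the only obstruction is the orbit of one point. A billiard has a continuum of grazing orbits, each of which constrains both past and future. It may also carry non-adapted measures, even of positive entropy \cite{CDLZ}, to which Pesin theory does not apply. We know of no earlier result of this kind for billiards. We do not know whether $E$ can be taken empty, and \cite{HJXZ} suggests that it cannot. Non-round scatterers, billiard flows and smoother observables are not treated here.

The paper is organized as follows. In Section \ref{s2} we solve the reflection equations for every radius, ignoring obstacles, and deduce a shadowing lemma. In Section \ref{s3} we exclude parameters, in the spirit of Benedicks and Carleson \cite{BC}, so that orbits of low complexity stay away from grazing. Section \ref{s4} gives a closing lemma, analogous to that of Katok \cite{Ka}, for every ergodic measure. In Section \ref{s5} we show that, for a dense set of observables, some minimizing measure has a nonsingular support of zero entropy. Generic zero entropy goes back to Morris \cite{Mo}, but our argument is different. In Section \ref{s6} we confine the minimizing measures to a horseshoe, where \cite{HLMXZ} applies, and construct the sub-action. Appendix \ref{app} collects the local facts on billiards.

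\section{A shadowing lemma for billiards}\label{s2}

The theorem is local in $t$. We fix $t_*\in I$ and a short compact interval $J\subset I$ around it. In Sections \ref{s2} and \ref{s3} the constants $C,a>0$ depend only on $J$. Let $\tau_->0$ be the least distance between two discs for $t\in J$.

Fix a sequence of discs $(D_j)$, finite or not, whose consecutive pairs are symbols, and a parameter $s\in[0,\max J]$. Let $\rho_j$ be the radius of $D_j$ at parameter $s$. A real sequence $\theta=(\theta_j)$ defines points $q_j\in\partial D_j$ with normals $n_j=n(\theta_j)$. Write $q_{j+1}-q_j=\tau_je_j$ with $e_j=n(\omega_j)$. This vector stays in a fixed open half-plane, so $\omega_j$ is an analytic function of $(s,\theta_j,\theta_{j+1})$. The law of reflection at $q_j$ reads
\begin{equation}\label{F}
F_j(\theta):=2\theta_j-\omega_j-\omega_{j-1}-\pi=0 .
\end{equation}
We fix the determination modulo $2\pi$ for which $F_j$ vanishes, or is small, along the sequence under study. Nearby trajectories on the same discs then solve the same equations. A solution of \eqref{F} is a trajectory exactly when its flights avoid the open discs.

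\begin{lemma}[Reflection equations]\label{green}
Let $\theta,\theta'$ be sequences at bounded distance. Put $f_k=|F_k(\theta)-F_k(\theta')|$ at interior indices and $f_k=|\theta_k-\theta_k'|$ at end indices. Then
\begin{equation}\label{G}
|\theta_i-\theta'_i|\le C\sum_kf_k\prod_{j\text{ strictly between }i\text{ and }k}\kappa_j ,
\end{equation}
where $\kappa_j\le e^{-a}$, and $\kappa_j\le C\max(|\langle n_j,e_j\rangle|+|\langle n_j,e_{j-1}\rangle|)$ with the maximum taken over the segment $[\theta,\theta']$. If $F(\theta)$ is bounded, then for any prescribed end values \eqref{F} has exactly one solution at bounded distance from $\theta$.
\end{lemma}

\begin{proof}
Put $p_j=\rho_j\langle n_j,e_j\rangle/\tau_j$ and $p'_j=-\rho_j\langle n_j,e_{j-1}\rangle/\tau_{j-1}$. Differentiation gives
\[
dF_j=(2+p_j+p_j')\,d\theta_j+p'_{j+1}\,d\theta_{j+1}+p_{j-1}\,d\theta_{j-1}.
\]
If $\langle n_j,e_j\rangle=-c<0$, the flight runs inside $D_j$ for a length $2\rho_jc$, so $\tau_j\ge2\rho_jc+\tau_-$. The same holds for the incoming flight. Hence $p_j$ and $p_j'$ are bounded, and $2+p_j+p_j'-|p_j|-|p_j'|\ge\kappa$ for a constant $\kappa>0$. This holds for every $\theta$, and therefore also for the Jacobian averaged over $[\theta,\theta']$.

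On a finite interval, the $i$-th row $(y_j)$ of the inverse Jacobian solves
\[
(2+p_j+p_j')y_j+p_jy_{j+1}+p'_jy_{j-1}=\delta_{ij},
\]
with $y=0$ at the ends. Induction from the right end gives $|y_j|\le\frac{|p_j'|}{|p_j'|+\kappa}|y_{j-1}|$ for $j>i$. The case $j<i$ is symmetric, and $|y_i|\le1/\kappa$. This proves \eqref{G}. Infinite intervals follow by exhaustion. In particular the Jacobian has a uniformly bounded inverse on $\ell^\infty$, and Hadamard's global inverse function theorem gives the last assertion.
\end{proof}

Every $x\in\Omega_t$ thus has a \emph{continuation} $x^s$, the solution of \eqref{F} on the same discs at parameter $s$. By the implicit function theorem it is analytic in $s\in[0,\max J]$ and extends holomorphically to a fixed complex neighbourhood of $J$. Moreover $|\theta_j(x^s)-\theta_j(x)|\le C|s-t|$.

\begin{lemma}[Coding]\label{code}
Let $J$ be short enough. If $x\in\Omega_t$ and $x'\in\Omega_{t'}$, with $t,t'\in J$, have the same word on $[-m,m]$, then $|\theta_j(x^{t'})-\theta_j(x')|\le Ce^{-am}$ for $j=0,1$. In particular $d(x_0,x_0')\le Ce^{-am}$ when $t=t'$.
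\end{lemma}

\begin{proof}
First let $x,x'\in\Omega_{t_*}$ have the same bi-infinite word. We use the classical monotone quadratic form $W_j=\langle e_j-e_j',q_j-q_j'\rangle$. Since $e_{j+1}-e_j=2\cos\psi_{j+1}\,n_{j+1}$,
\begin{multline*}
W_{j+1}-W_j=(\tau_j+\tau_j')(1-\langle e_j,e_j'\rangle)\\
+2\rho_{j+1}(\cos\psi_{j+1}+\cos\psi'_{j+1})(1-\langle n_{j+1},n'_{j+1}\rangle)\ge0 .
\end{multline*}
As $W$ is bounded, $e_j-e_j'\to0$ when $|j|\to\infty$. Hence $W_j\to0$ at both ends, and $W=0$. So $e_j=e_j'$ for all $j$, and $q_j=q_j'$ at every non-grazing vertex. Such a vertex exists by finite horizon, so $x=x'$.

By compactness there is $k$ such that, for $J$ short, the trajectories of the lemma are close on $[-m+k,m-k]$. There $x^{t'}$ and $x'$ solve the same equations, and \eqref{G} applies.
\end{proof}

\begin{definition}
A trajectory segment $x_{[0,n]}$, $n\ge1$, is \emph{$\delta$-free} if, for all $|b|,|b'|\le\delta$, the solution of \eqref{F} with end values $\theta_0+b$ and $\theta_n+b'$ is a trajectory segment.
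\end{definition}

Clearances are Lipschitz functions of $(\theta_j,\theta_{j+1})$. So \eqref{G} shows that $x_{[0,n]}$ is $(c/C)$-free as soon as
\begin{equation}\label{crit}
\sigma(T^jx)\ge c\,e^{-a\min(j,n-j)/2}\qquad(0\le j<n).
\end{equation}

\begin{proposition}[Shadowing lemma]\label{shadow}
Consider a bi-infinite sequence of $\delta$-free segments, each ending within $\varepsilon\le\delta/C$ of the beginning of the next. Then a trajectory $y$ follows them, at distance at most $C\varepsilon e^{-a\ell}$ at times that are $\ell$ steps away from the junctions. It depends measurably and equivariantly on the sequence, and is periodic if the sequence is. The Birkhoff sum of $\phi\in C^\alpha(M)$ over each segment changes by at most $C_\alpha\|\phi\|_\alpha\varepsilon^\alpha$.
\end{proposition}

\begin{proof}
Concatenate the angles $\theta_j$. Then $|F_j|\le C\varepsilon$ at a junction and at the preceding index, and $F_j=0$ elsewhere. Lemma \ref{green} gives a unique solution of \eqref{F}, which satisfies the stated bound. On each segment it solves a boundary problem whose end values have moved by at most $\delta$. It is therefore a trajectory.
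\end{proof}

\section{Excluding the bad radii}\label{s3}

When $\sigma(x)\le\tau_-/2$, the clearance is the value of one of finitely many analytic functions $g$ of $(t,\theta_0,\theta_1)$, which we call \emph{gauges}. They are $\langle n_0,e_0\rangle$, $-\langle n_1,e_0\rangle$, and, for a third disc $D$, the signed distance from the centre of $D$ to the line $q_0q_1$ minus the radius of $D$. Let $g_x(s)$ be the value of this gauge on the continuation $x^s$.

\begin{lemma}[No persistent tangency]\label{remez}
There is an integer $k_*$ such that, for all $t\in J$, all $x\in\Omega_t$ with $\sigma(x)\le\tau_-/2$ and all $\varepsilon>0$, the set $\{s\in J:|g_x(s)|\le\varepsilon\}$ is covered by $k_*$ intervals of length $C\varepsilon^{1/k_*}$.
\end{lemma}

\begin{proof}
By \eqref{G}, the $g_x$ form a compact family of holomorphic functions near $J$. Suppose none of them vanishes identically. Then $|g_x(s)|\ge C^{-1}\prod_i|s-s_i|$ on $J$, with a bounded number of complex zeros $s_i$, and the lemma follows.

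Assume then that $g_x\equiv0$. If $g$ is a cosine, the corresponding vertex of $x^s$ is grazing for all $s$ near $t$. Deleting this vertex gives a continuation with a persistently tangent flight. We may thus assume that $g$ is the gauge of a third disc $D$.

At $s=0$ the vertices are the centres of the discs. So the centres of $D_0$, $D_1$ and $D$ are aligned, and by (G) these discs are $\Gamma$-translates of one another. At parameter $t$ the flight lies in the convex hull of $D_0\cup D_1$ and touches $D$, so $D$ lies between $D_0$ and $D_1$. Since the flight does not enter $D$, it lies on a common tangent of the three discs. Its $\Gamma$-translates then cover a line that avoids all open discs. This contradicts finite horizon.
\end{proof}

Fix $\gamma>0$. We remove from $J$ two sets of zero $\gamma$-dimensional Hausdorff measure, and prove Theorem \ref{main} for the remaining parameters. As $\gamma$ is arbitrary, this suffices.

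Let $\eta_0>0$ be small. A set $S\subset\A^\ell$ is \emph{thin} if $\ell\ge1/\eta_0$ and $|S|\le e^{\eta_0\ell}$. A word of length $n$ is \emph{$S$-typical} if at most $\eta_0n$ of its subwords of length $\ell$ lie outside $S$.

\begin{proposition}[Typical words do not graze]\label{D1}
If $\eta_0$ is small enough, the following holds for all $t\in J$ outside an $\mathcal H^\gamma$-null set. For every thin $S$ there is $m_0$ such that $\sigma(x)\ge e^{-am/2}$ whenever $m\ge m_0$ and the word of $x\in\Omega_t$ on $[-m,m]$ is $S$-typical.
\end{proposition}

\begin{proof}
Among the $\ell$ tilings of a typical word by blocks of length $\ell$, one has at most $\eta_0n/\ell$ blocks outside $S$. For thin $S$ the number of typical words of length $n$ is therefore at most
\[
\ell\,2^{n/\ell}|S|^{n/\ell}|\A|^{\eta_0n+2\ell}\le C_\ell\,e^{\eta_0(2+\log|\A|)n}.
\]
Fix such a word on $[-m,m]$, a gauge, and one pair $(t,x)$ with this word and this gauge that violates the conclusion. If $(t',x')$ is another such pair, Lemma \ref{code} gives $|g_x(t')|\le Ce^{-am/2}$. By Lemma \ref{remez}, all these $t'$ lie in $k_*$ intervals of length $Ce^{-am/(2k_*)}$. For small $\eta_0$, the $\gamma$-th powers of the lengths are summable over all words and all $m$. We conclude by the Borel--Cantelli lemma, since there are countably many $S$.
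\end{proof}

\begin{corollary}[Near-grazing steps are rare]\label{rare}
Let $t$ satisfy Proposition \ref{D1}.
\begin{enumerate}
\item No invariant probability charges $\{\sigma=0\}$.
\item For every $\eta>0$ there are $\sigma_0,L_0>0$ such that every segment of length $L$ has at most $\eta L+L_0$ steps with $\sigma<\sigma_0$.
\item For all $\eta,K>0$ and all small $r$, the trajectories with $x_0$ in a given ball of radius $r$ have at most $e^{\eta L}$ initial words of length $L=\lfloor K\log\log(1/r)\rfloor$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Lemma \ref{disp}, segments with a given word that are grazing at both ends are isolated. So there are only countably many segments that are grazing at both ends. Suppose $\mu(\sigma=0)>0$. By recurrence, almost every $x$ with $\sigma(x)=0$ has further tangencies, so $x_0$ belongs to a countable set. By recurrence again, $x_n=x_0$ for some $n\ge1$. Counting all tangencies as vertices, we obtain a singular periodic trajectory. Its words of a large length $\ell$ form a thin set, which contradicts Proposition \ref{D1}.

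(2) By (1) and compactness, $\sup_\nu\nu(\sigma\le\sigma_0)\to0$ as $\sigma_0\to0$. Apply this to weak limits of empirical measures of long segments.

(3) Apply (2) with $\eta_1$ such that $\eta_1K<1$ and $|\A|^{\eta_1}<e^{\eta/2}$. Take two trajectories starting in the ball, with the same first $j\le L$ symbols. By Lemma \ref{step}, $\log(1/d)$ decreases by at most $\log(B/\sigma_0)$ at a step with $\sigma\ge\sigma_0$. At any other step it is at worst halved and decreased by $\log B$. Hence
\[
\log\frac1{d(x_j,y_j)}\ge2^{-\eta_1L-L_0}\log\frac1{2r}-L\log\frac B{\sigma_0},
\]
which tends to infinity as $r\to0$. Lemma \ref{tree} concludes.
\end{proof}

Expansion is unbounded near grazing, so a set of box dimension zero could a priori carry many words. The next proposition therefore needs a second exclusion. There we measure time by the accumulated expansion.

\begin{proposition}[Small invariant sets do not graze]\label{D2}
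For all $t\in J$ outside an $\mathcal H^\gamma$-null set, every closed invariant set $Z\subset\Omega_t$ whose projection to $M$ has upper box dimension zero consists of nonsingular trajectories.
\end{proposition}

\begin{proof}
Let $\eta>0$ be small, to be fixed at the end. Suppose that $t$ satisfies Proposition \ref{D1}, and that such a set $Z$ contains a trajectory with $\sigma(x)=0$. Choose rational $\sigma_0,L_0$ as in Corollary \ref{rare}(2). Next choose a dyadic $\delta$, very small in terms of $\eta,\sigma_0,L_0$, such that the projection of $Z$ is covered by a family $\mathcal S$ of at most $\delta^{-\eta}$ grid squares of side $\delta$. Let $J'$ be a dyadic interval of length $\delta$ containing $t$.

There are countably many choices of these data, so we fix them. Let $\mathcal X$ be the set of pairs $(t,x)$ such that $t\in J'\cap J$, $\sigma(x)=0$, all $x_j$ lie in squares of $\mathcal S$, and $x$ satisfies Corollary \ref{rare}(2) with these constants. We must show that the parameters occurring in $\mathcal X$ form an $\mathcal H^\gamma$-null set.

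\emph{Step 1: records.} Let $B\ge e$ be as in Lemma \ref{step}. Put $j_0=0$, and let $j_{i+1}$ be the least $j>j_i$ with
\[
\prod_{j_i<l\le j}\frac{\cos\psi_l}{B}\le\delta^{1/4}.
\]
Then $j_{i+1}-j_i\le\log(1/\delta)$. Define $j_{-1},j_{-2},\dots$ by reversing time. The \emph{record of order $k$} consists of the gauge of $x$, the times $j_i$ and the squares containing $x_{j_i}$ for $|i|\le k$, and the word between $j_{-k}$ and $j_k$.

By Lemma \ref{step}, two elements of $\mathcal X$ that start a stage in the same square stay $C\delta^{3/4}$-close before the stage ends, as long as their symbols agree. By Lemma \ref{tree}, given the initial square and the length of a stage, there are at most $|\A|^{2\eta\log(1/\delta)}$ possible words for that stage. The number of records of order $k$ is therefore at most $\delta^{-C_1\eta k}$, where $C_1$ depends only on $|\A|$.

\emph{Step 2: a record nearly determines the parameter.} Let $(t,x)$ and $(t',x')$ have the same record of order $k$. On $[j_{-k},j_k]$, both $x^{t'}$ and $x'$ are $C\delta^{3/4}$-close to $x$ and solve \eqref{F} at $t'$. So \eqref{G} holds for them with
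\[
\kappa_j\le\min\big(e^{-a},\,C(\cos\psi_j(x)+\delta^{3/4})\big).
\]
Consider one stage. If $\cos\psi_j\le\delta^{1/2}$ at one of its times, then $\kappa_j\le\delta^{1/4}$ at that time. Otherwise, at all its times,
\[
\kappa_j\le\min(e^{-a},2C\cos\psi_j)\le(\cos\psi_j/B)^{4b}
\]
for a constant $b\in(0,1/4]$ depending only on $J$. In both cases the product of the $\kappa_j$ over the stage is at most $\delta^b$. Since the gauge vanishes on $x'$, we get $|g_x(t')|\le C\delta^{b(k-2)}$.

By Lemma \ref{remez}, the parameters with a given record lie in $k_*$ intervals of length $C\delta^{b(k-2)/k_*}$. Take $\eta<\gamma b/(C_1k_*)$. Then the sum, over all records, of the $\gamma$-th powers of these lengths tends to $0$ as $k\to\infty$.
\end{proof}

From now on $t$ is fixed and satisfies Propositions \ref{D1} and \ref{D2}. Constants may depend on $t$, $\alpha$ and the observable.

\section{A closing lemma for all ergodic measures}\label{s4}

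By Lemma \ref{code}, the symbols generate the Borel $\sigma$-algebra of $\Omega_t$. Combined with Proposition \ref{shadow}, the following statement allows us to close and recombine typical segments. No integrability of the derivative is required.

\begin{proposition}\label{close}
Let $\mu$ be ergodic. There are $\delta>0$, $n_0\ge1$ and a set $P$ with $\mu(P)>7/8$ such that $x_{[0,n]}$ is $\delta$-free whenever $x\in P$, $T^nx\in P$ and $n\ge n_0$.
\end{proposition}

\begin{proof}
By Corollary \ref{rare}, almost every trajectory is nonsingular.

\emph{Case of zero entropy.} The Shannon--McMillan theorem gives a thin set $S$ of measure greater than $1-\eta_0$. For almost every $x$ and all large $j$, the words of $x$ on $[0,2j]$ and on $[-2j,0]$ are $S$-typical. By Proposition \ref{D1}, the set
\[
P=\{x:\sigma(T^jx)\ge c\,e^{-a|j|/2}\text{ for all }j\in\Z\}
\]
has measure close to $1$ for small $c$. Criterion \eqref{crit} applies.

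\emph{Case of positive entropy.} Let $\mathcal F_n$ be generated by the symbols of index at most $n$. Fix $k$ so large that trajectories with the same word on $[-k,k]$ are, at time $0$, much closer than the constant $\varepsilon_0$ of Lemma \ref{disp}.

Since the entropy is positive, the conditional measures given $\mathcal F_k$ are non-atomic. Moreover $\theta_0$ is injective on the nonsingular trajectories of an atom of $\mathcal F_k$. Indeed, two such trajectories with the same $\theta_0$ and different $\psi_0$ would separate in the past, by Lemma \ref{disp}. Hence, for small $\delta$, the following set has measure close to $1$:
\[
U=\big\{x:\ \mu\big(\pm(\theta_0-\theta_0(x))>3\delta\mid\mathcal F_k\big)(x)>\delta\ \text{ for both signs}\big\}.
\]
Reversing time, we get a set $W$ of measure close to $1$ with the following property. For $x\in W$, there are two trajectories with the same word as $x$ on $[-k,\infty)$, one with $\theta_0>\theta_0(x)+3\delta$ and one with $\theta_0<\theta_0(x)-3\delta$. By martingale convergence, for large $n_0$ the set
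\[
P=\{x\in U\cap W:\ \mu(W\mid\mathcal F_n)(x)>1-\delta\text{ for all }n\ge n_0\}
\]
has measure greater than $7/8$.

Let $x,T^nx\in P$ with $n\ge n_0$. Conditioning on $\mathcal F_{n+k}$, we find $x^+,x^-\in W$ that have the same word as $x$ on $(-\infty,n+k]$ and satisfy $\pm(\theta_n(x^\pm)-\theta_n(x))>3\delta$. If $n_0$ is large, then $|\theta_0(x^\pm)-\theta_0(x)|<\delta$.

Let $y,y'$ be the two trajectories attached to $x^+\in W$. Their angles $\theta_0$ lie on either side of $[\theta_0(x)-\delta,\theta_0(x)+\delta]$. Their angles $\theta_n$ are within $Ce^{-an}<\delta$ of $\theta_n(x^+)$. They never separate in the future, so $\Delta\theta_n\Delta\psi_n<0$ by Lemma \ref{disp}. The same lemma, with time reversed, joins them by a continuous family of segments on $[0,n]$. Thus for every $|b|\le\delta$ there is a segment with the word of $x$, with $\theta_0=\theta_0(x)+b$, and with $\theta_n>\theta_n(x)+\delta$. Likewise $x^-$ gives one with the same $\theta_0$ and with $\theta_n<\theta_n(x)-\delta$.

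These two segments start from the same point of the boundary. Lemma \ref{disp}, applied forward, joins them through segments starting from that point. So every end value $\theta_n(x)+b'$ with $|b'|\le\delta$ is attained. All these segments are close to $x_{[0,n]}$, so they are the solutions of \eqref{F} with these end values.
\end{proof}

\section{Minimizing measures that avoid grazing}\label{s5}

\begin{proposition}\label{dense}
For a dense set of $\phi\in C^\alpha(M)$, some ergodic minimizing measure has a support that is nonsingular and has zero topological entropy.
\end{proposition}

\begin{proof}
\emph{Step 1: a quadratic inequality.} Let $H$ be the Sobolev space $H^3(M)$, which embeds in the continuously differentiable functions. We use the principle of Borwein and Preiss \cite{BP}: if $\Phi$ is lower semicontinuous and bounded below on a Hilbert space, then there are points $g_0$, with $\Phi(g_0)$ arbitrarily close to $\inf\Phi$, that minimize $\Phi+c\|\cdot-v\|^2$ for some $c>0$ and some $v$. Compare also \cite{Fa}.

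Apply it to $\Phi(g)=\overline{\phi+g}+K\|g\|_H^2$ with $K$ large. Then $g_0$ is small, and we replace $\phi$ by $\phi+g_0$. We obtain a linear form $\lambda$ on $H$ with
\[
\overline{\phi+g}\ge\bar\phi+\lambda(g)-C\|g\|_H^2\qquad(g\in H).
\]
Let $\mu$ be an ergodic minimizing measure. Since $\overline{\phi+g}\le\bar\phi+\mu(g)$, we have $\lambda=\mu$ on $H$. For any invariant $\nu$ we have $\overline{\phi+g}\le\nu(\phi+g)$. Optimizing over the multiples of $g$ gives
\begin{equation}\label{quad}
|\nu(g)-\mu(g)|\le C\,(\nu(\phi)-\bar\phi)^{1/2}\,\|g\|_H .
\end{equation}
A bump function of height $1$ and width $r$ has norm at most $Cr^{-2}$ in $H$. Let $\delta,n_0,P$ be given by Proposition \ref{close}.

\emph{Step 2: $\mu$ has zero entropy.} Fix large $K_0,K$ and a small $\eta$. For small $\varepsilon$, put $n=\lceil K_0\log(1/\varepsilon)\rceil$ and partition $M$ into $O(\varepsilon^{-2})$ cells of diameter at most $\varepsilon$. Let $P_n=P\cap T^{-n}P$, so that $\mu(P_n)>3/4$. Given $x\in P_n$, a \emph{partner} of $x$ is a point $y$ drawn from $\mu|_{P_n}$, conditioned on $y_0$ and $y_n$ lying in the same cells as $x_0$ and $x_n$.

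Fix $g\in H$. Draw $x$ from $\mu$ and cut it into consecutive blocks of length $n$. For each block that belongs to $P_n$, draw an independent partner. Form two sequences of blocks. Where there is a partner, the first sequence takes whichever of the two blocks has the larger sum $S_ng$, and the second sequence takes the other one. Elsewhere both keep the blocks of $x$.

The blocks in $P_n$, their partners and the stretches between them are $\delta$-free, and the jumps are at most $\varepsilon$. Proposition \ref{shadow} gives two random trajectories that are stationary under $T^n$. Averaging their laws gives invariant measures $\nu_+$ and $\nu_-$. A block and its partner have the same law, so
\[
\nu_+(\phi)+\nu_-(\phi)=2\bar\phi+O(\varepsilon^\alpha).
\]
Each term on the left is at least $\bar\phi$, hence each is at most $\bar\phi+C\varepsilon^\alpha$. Applying \eqref{quad} to $\nu_\pm$ yields
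\begin{equation}\label{swap}
\mathbb E\big[\mathbf 1_{P_n}(x)\,|S_ng(x)-S_ng(y)|\big]\le Cn\,\varepsilon^{\alpha/2}\|g\|_H .
\end{equation}

Put $r=\varepsilon^{\alpha/10}$. For each square of a grid of mesh $r$, apply \eqref{swap} to a bump that equals $1$ on the square and is supported within distance $r$ of it. Sum over the $O(r^{-2})$ squares. Outside an event of probability $Cnr^{-4}\varepsilon^{\alpha/2}=o(1)$, each of $y_0,\dots,y_{n-1}$ lies within $3r$ of one of $x_0,\dots,x_{n-1}$.

By Fubini's theorem we can choose one reference block $x$ for each pair of cells, so that this property holds for a set of $y$ of measure at least $1/2$. Cut the word of $y$ into pieces of length $L=\lfloor K\log\log(1/3r)\rfloor$. By Corollary \ref{rare}(3), these $y$ have at most
\[
C\varepsilon^{-4}\,(n\,e^{\eta L})^{n/L+1}
\]
words of length $n$. Since $(\log n)/L\to1/K$, the Shannon--McMillan theorem gives $h(\mu)\le4/K_0+1/K+\eta$. Hence $h(\mu)=0$.

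\emph{Step 3: the support has box dimension zero.} We may assume that $\mu$ is not periodic. For small $\varepsilon$, the points of $P$ with $d(x_0,x_j)>\varepsilon$ for $1\le j<n_0$ have measure greater than $3/4$. By Step 2 and Lemma \ref{code}, they contain a set $A$ of measure $\varepsilon^{o(1)}$ whose projection to $M$ has diameter at most $\varepsilon$.

Let $n(x)\ge n_0$ be the first return time to $A$. Each return segment can be closed by Proposition \ref{shadow}, so $S_{n(x)}(\phi-\bar\phi)(x)\ge-C\varepsilon^\alpha$. By Kac's formula, this sum has mean $0$ on $A$, and $n(x)$ has mean $1/\mu(A)$. By Markov's inequality, some $x\in A$ has $n(x)\le3/\mu(A)$ and $S_{n(x)}(\phi-\bar\phi)(x)\le2C\varepsilon^\alpha$. Closing this segment gives a periodic orbit $O_\varepsilon$ of period $\varepsilon^{-o(1)}$. By \eqref{quad}, its invariant measure $\nu_\varepsilon$ satisfies
\[
|\nu_\varepsilon(g)-\mu(g)|\le C\varepsilon^{\alpha/2}\|g\|_H .
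\]

Every point of $O_{\varepsilon/2}$ has mass at least $\varepsilon^{o(1)}$. Testing $\nu_{\varepsilon/2}-\nu_\varepsilon$ on a bump of width $\varepsilon^{\alpha/8}$ shows that such a point lies within $\varepsilon^{\alpha/8}$ of $O_\varepsilon$ in $M$. Iterate, and use that $\nu_\varepsilon\to\mu$ on $M$. The projection of $Z=\operatorname{supp}\mu$ then lies within $C\varepsilon^{\alpha/8}$ of $O_\varepsilon$. So it has upper box dimension zero.

\emph{Step 4: conclusion.} By Proposition \ref{D2}, $Z$ is nonsingular, so $\sigma$ is bounded below on $Z$. By Lemma \ref{step}, points of $Z$ that are $e^{-C\ell}$-close in $M$ have the same word of length $\ell$. Hence $Z$ has $e^{o(\ell)}$ words of length $\ell$.
\end{proof}

\section{Horseshoes and the positive Liv\v{s}ic criterion}\label{s6}

Let $Z$ be the support of an ergodic measure, and assume that it is nonsingular and has zero topological entropy. We identify $Z$ with its projection to $M$, and put $\chi=\dist(\cdot,Z)$. Let $S$ be the set of words of $Z$ of length $\ell=2k+1$. Let $\Lambda\supset Z$ be the set of trajectories all of whose words of length $\ell$ lie in $S$. We fix $k$ so large that $S$ is thin and, by Lemma \ref{code}, $\Lambda$ is nonsingular. By Lemma \ref{step}, there is $\zeta_1>0$ such that the word of $x$ on $[-k,k]$ lies in $S$ whenever $\chi(x_0)\le\zeta_1$.

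The set $\Lambda$ is a locally maximal hyperbolic set of the collision map, which is smooth near $\Lambda$. We use two known results on it.

\begin{enumerate}
\item[(H1)] Every $\alpha$-H\"older function on $\Lambda$ has an $\alpha$-H\"older sub-action on $\Lambda$. For $\alpha=1$ the sub-action can be chosen on a neighbourhood of $\Lambda$. This is \cite[Theorem 1.3]{STY} for $\alpha=1$. For $\alpha<1$, use \cite{Bo}, or the same proof with the metric $d^\alpha$.
\item[(H2)] A dense set of functions in $C^\alpha(\Lambda)$ have a neighbourhood on which one periodic orbit carries the unique minimizing measure of $T|_\Lambda$. This is \cite[Theorem 2.1, Propositions 3.1 and 3.2]{HLMXZ}. Its hypotheses are that $T|_\Lambda$ is Lipschitz, that close orbits are exponentially close, that periodic pseudo-orbits are shadowed with a Lipschitz bound, and (H1). They follow here from Lemma \ref{step}, Lemma \ref{green} and Proposition \ref{shadow}.
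\end{enumerate}

Let $0<\zeta<\zeta_1$, and consider a finite or infinite piece of trajectory. A time $j$ is \emph{far} if $\chi(x_j)>\zeta$. It is \emph{good} if, in every interval of the piece having $j$ as an endpoint, the proportion of far times is at most $\eta_0$. A good time is not far.

\begin{lemma}\label{good}
\begin{enumerate}
\item There is $\delta>0$ such that, for all small $\zeta$, the segment between any two good times is $\delta$-free.
\item In a finite maximal interval without good times, the proportion of far times is at least $\eta_0/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $j$ lie between two good times, at distance $m$ from the nearer one. The word on $[j-m,j+m]$ is $S$-typical. So $\sigma(T^jx)\ge e^{-am/2}$ if $m\ge m_0$, by Proposition \ref{D1}. If $m<m_0$ and $\zeta$ is small, then $x_j$ is close to $Z$ and $\sigma(T^jx)\ge\frac12\min_Z\sigma$. Criterion \eqref{crit} applies.

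(2) Each time of the interval is an endpoint of an interval with proportion greater than $\eta_0$. If the latter reaches a neighbouring good time, remove the part starting at that good time. The proportion remains greater than $\eta_0$. From the resulting cover, extract a subcover of multiplicity at most two.
\end{proof}

\begin{proposition}[Confinement]\label{conf}
Suppose that $Z$ is the support of an ergodic minimizing measure of $\phi\in C^\alpha(M)$, and let $\varepsilon>0$. If $\|g\|_\alpha$ is small enough, then every minimizing measure of $\phi'=\phi+\varepsilon\chi^\alpha+g$ is carried by $\Lambda$.
\end{proposition}

\begin{proof}
Normalize $\bar\phi=0$, so that $|\overline{\phi'}|\le\|g\|_\alpha$. By (H1), $\phi=u\circ T-u$ on $Z$, with $u$ H\"older. We first choose $\zeta$ small, and then $\|g\|_\alpha$ small. By ergodicity and compactness, there is $n_1=n_1(\zeta)$ with the following property. Any two points within $\zeta$ of $Z$ are joined, up to $2\zeta$ at each end, by a segment of $Z$ of length between $1$ and $n_1$. Segments of $Z$ are uniformly free by \eqref{crit}.

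Let $\nu$ be an ergodic minimizing measure of $\phi'$, and let $x$ be a $\nu$-typical trajectory. Since $\nu(\phi)\ge0$, we have $\varepsilon\,\nu(\chi^\alpha)\le2\|g\|_\alpha$. So we may assume that $\nu(\chi>\zeta)<\eta_0/3$. By the maximal ergodic inequality, good times then have positive frequency.

Call \emph{excursion} a segment between consecutive good times that contains a point with $\chi>\zeta_1$. Suppose $\nu(\Lambda)<1$. Then excursions have positive frequency.

Consider an excursion $w$, of length $n\ge2$, and write $S\phi(w)$ for the Birkhoff sum along it. Let $z$ be a connecting segment of $Z$ from the beginning of $w$ to its end, and let $z'$ be one from its end to its beginning. Since $\phi$ is a coboundary on $Z$, we have $S\phi(z)+S\phi(z')=O(\zeta^\alpha)$. By Lemma \ref{good} and Proposition \ref{shadow}, $w$ followed by $z'$ can be closed, so $S\phi(w)+S\phi(z')\ge-C\zeta^\alpha$. Hence $S\phi(w)\ge S\phi(z)-C\zeta^\alpha$.

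By Lemma \ref{good}(2), $S\chi^\alpha(w)\ge\zeta_1^\alpha/2+\eta_0\zeta^\alpha n/8$, whereas $\chi=0$ on $z$. Therefore
\[
S(\phi'-\overline{\phi'})(w)-S(\phi'-\overline{\phi'})(z)
\ge\frac{\varepsilon\zeta_1^\alpha}2-C\zeta^\alpha+\frac{\varepsilon\eta_0\zeta^\alpha}8\,n-2\|g\|_\alpha(n+n_1).
\]
With our choices, the right side is at least $\varepsilon\zeta_1^\alpha/4$.

Replace every excursion of $x$ by its segment $z$. The remaining pieces join good times, so they are free. Proposition \ref{shadow} gives a trajectory, with a further error $O(\zeta^\alpha)$ per excursion. Along it, the Birkhoff sums of $\phi'-\overline{\phi'}$ tend to $-\infty$ linearly. This contradicts the definition of $\overline{\phi'}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}, item 1]
The set of locked observables is open by definition. By Propositions \ref{dense} and \ref{conf}, every nonempty open subset of $C^\alpha(M)$ contains a ball on which all minimizing measures are carried by one nonsingular set $\Lambda$. The restriction map $C^\alpha(M)\to C^\alpha(\Lambda)$ is continuous and onto, hence open. By (H2), the ball contains a locked observable.
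\end{proof}

For the sub-action, we check a version of the positive Liv\v{s}ic criterion of \cite{STY} and use their Lax--Oleinik construction.

\begin{proof}[\bf Proof of Theorem \ref{main}, item 2]
Let $\phi$ be a Lipschitz observable locked on the orbit $O$, with $\bar\phi=0$. We use the notation above with $Z=\Lambda=O$. For small $c>0$, the orbit $O$ also minimizes $\phi-2c\chi$. By (H1), after decreasing $\zeta_1$, there is a Lipschitz function $u_0$ on $M$ such that
\[
G(x):=\phi(x_0)-2c\chi(x_0)-u_0(x_1)+u_0(x_0)
\]
is nonnegative when $\chi(x_0)\le\zeta_1$. The function $G$ vanishes on $O$, and $\nu(G)\ge0$ for every invariant $\nu$.

\emph{Step 1. There is $\zeta'\in(0,\zeta_1)$ such that $S_n(G+c\chi)(x)\ge0$ whenever $\chi(x_0),\chi(x_n)\le\zeta'$.}

Fix a small $\zeta$. By compactness there is $n_2$ such that the sum of $G+c\chi$ is nonnegative on every segment of length at least $n_2$ whose proportion of far times is at least $\eta_0/3$. Take $\zeta'$ so small that the first and the last $n_2+1$ times of $x_{[0,n]}$ are not far.

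Consider the part before the first good time of this piece and the part after the last one, or the whole piece if there is no good time. By Lemma \ref{good}(2), each of these parts is either empty, or long with many far times. So its contribution is nonnegative.

The remaining middle part is free, and it can be closed by a segment of $O$. So its sum of $G$ is at least $-C\zeta$. If it leaves $\{\chi\le\zeta_1\}$, its sum of $c\chi$ is at least $c\zeta_1>C\zeta$. Otherwise $G\ge0$ along it. This proves Step 1.

\emph{Step 2: the positive Liv\v{s}ic criterion.} A \emph{chain} ending at $p\in M$ is a sequence $x^0,\dots,x^{n-1}\in\Omega_t$ with $n\ge1$. We put $p_i=x^i_0$ for $i<n$ and $p_n=p$. Its cost is
\[
\sum_{i<n}\big[G(x^i)+2c\chi(p_i)+K\,d(x^i_1,p_{i+1})\big].
\]
We claim that costs are bounded below when $K$ is large. Cut the chain at the indices where $\chi(p_i)\le\zeta'$. A piece of length one between two cuts has nonnegative cost.

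Suppose that, for a sequence $K\to\infty$, there are pieces of negative cost whose lengths tend to infinity. Their average jump tends to $0$. So their empirical measures on the flights $(x^i_0,x^i_1)$ accumulate on a measure with equal marginals. Its Markov extension is an invariant measure $\nu$ with $\nu(\chi)\ge\zeta'$ and $\nu(G+2c\chi)\le0$, which is impossible.

Suppose next that, for a sequence $K\to\infty$, there are pieces of negative cost and fixed length $n\ge2$ between two cuts. They accumulate on a true segment. This segment has $\chi\le\zeta'$ at both ends, $\chi\ge\zeta'$ in between, and $S_n(G+2c\chi)\le0$. This contradicts Step 1.

For large $K$, only the first and the last piece can therefore have negative cost, and only if their length is bounded. The claim follows.

Let $v(p)$ be the infimum of the costs of the chains ending at $p$. Then $v$ is finite and $K$-Lipschitz. Appending $x$ to a chain gives $v(x_1)\le v(x_0)+G(x)+2c\chi(x_0)$. So $u=u_0+v$ is a Lipschitz sub-action.
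\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Both $\bar\phi$ and the infimum of the averages of $\phi$ over nonsingular periodic orbits are $1$-Lipschitz functions of $\phi$ for the uniform norm. They agree on locked observables, which are uniformly dense. So they agree everywhere. The second assertion follows from item 2 of Theorem \ref{main}.
\end{proof}

\appendix
\section{Local dynamics of the collision map}\label{app}

The first two lemmas are standard for dispersing billiards \cite{CM}. We state them in a form that allows grazing vertices. Both also hold backward in time, after replacing $\psi$ by $-\psi$.

\begin{lemma}[Dispersion]\label{disp}
There are $\varepsilon_0>0$ and $\lambda_0>1$ with the following property. Let $x_{[0,n]}$ and $y_{[0,n]}$ be segments of the same table, with the same word, and $\varepsilon_0$-close at all times. Assume that $x_0\ne y_0$ and that their differences satisfy $\Delta\theta_0\Delta\psi_0\ge0$. Then for $1\le j\le n$,
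\[
\Delta\theta_j\Delta\psi_j>0,\qquad|\Delta\theta_j+\Delta\psi_j|\ge\lambda_0^{\,j}\,|\Delta\theta_0+\Delta\psi_0| .
\]
Moreover, every point of the straight segment $[x_0,y_0]\subset M$ starts a trajectory segment with the same word. Along this family, each $\theta_j$ and each $\psi_j$ varies continuously and monotonically.
\end{lemma}

\begin{proof}
Consider a curve in $M$ along which $\theta$ and $\psi$ vary in the same sense. The rays issued from it do not cross. The two extreme rays hit $D_1$. Every intermediate ray crosses the chord that joins the two points of impact, so it hits $D_1$ without grazing. No other disc fits in the thin region between the extreme flights. With $\omega=\theta+\psi$,
\[
d\theta_1=-\frac{\rho_0\cos\psi_0\,d\theta_0+\tau_0\,d\omega_0}{\rho_1\cos\psi_1},\qquad
d\psi_1=d\theta_1-d\omega_0 .
\]
So $\theta_1$ and $\psi_1$ vary strictly in the same sense, and $|d\omega_1|\ge(1+2\tau_-/\rho_1)|d\omega_0|$. We conclude by induction.
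\end{proof}

\begin{lemma}[One step]\label{step}
There is $B\ge e$ with the following property. Let $t,t'\in J$, $x\in\Omega_t$ and $y\in\Omega_{t'}$, and put $\Delta_j=d(x_j,y_j)+|t-t'|$.
\begin{enumerate}
\item If $\sigma(x)>0$ and $\Delta_0\le\sigma(x)^2/B$, then $x$ and $y$ have the same $0$-th symbol.
\item If they have the same $0$-th symbol, then $\Delta_1\le B\min\big(\Delta_0/\cos\psi_1(x),\sqrt{\Delta_0}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The signed distance from the centre of a nearby disc to the outgoing line is a Lipschitz function of $(t,x_0)$. For the disc that is hit, it equals $\pm\rho_1\sin\psi_1$. This gives item 1. Item 2 follows from the identity $\theta_1=\omega_0+\pi+\psi_1$ and the inequality
\[
|\psi-\psi'|\le C\min\big(|\sin\psi-\sin\psi'|/\cos\psi,\ |\sin\psi-\sin\psi'|^{1/2}\big),
\]
valid on $[-\pi/2,\pi/2]$.
\end{proof}

\begin{lemma}[Counting words]\label{tree}
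Consider a family of trajectories, possibly of different tables with parameters in $J$. Assume that each has at most $k$ steps in $[0,L)$ with $\sigma<\sigma_0$. Assume also that any two of them with the same first $j<L$ symbols satisfy $\Delta_j\le\sigma_0^2/B$. Then the family has at most $|\A|^k$ initial words of length $L$.
\end{lemma}

\begin{proof}
Arrange the initial words in a tree. By Lemma \ref{step}, a node can branch only if all the trajectories through it have $\sigma<\sigma_0$ at that step. Each path from the root to a leaf therefore meets at most $k$ branching nodes, and each node has at most $|\A|$ children.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} M. Benedicks, L. Carleson, On iterations of $1-ax^2$ on $(-1,1)$, \emph{Ann. of Math.} 122 (1985), 1--25.
\bibitem{BP} J. M. Borwein, D. Preiss, A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions, \emph{Trans. Amer. Math. Soc.} 303 (1987), 517--527.
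\bibitem{Bo} T. Bousch, Le lemme de Ma\~n\'e-Conze-Guivarc'h pour les syst\`emes amphi-dynamiques rectifiables, \emph{Ann. Fac. Sci. Toulouse Math.} 20 (2011), 1--14.
\bibitem{CM} N. Chernov, R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.
\bibitem{CDLZ} V. Climenhaga, M. Demers, Y. Lima, H. Zhang, Lyapunov exponents and nonadapted measures for dispersing billiards, arXiv:2308.08042.
\bibitem{Co} G. Contreras, Ground states are generically a periodic orbit, \emph{Invent. Math.} 205 (2016), 383--412.
\bibitem{Fa} M. Fabian, Lipschitz smooth points of convex functions and isomorphic characterizations of Hilbert spaces, \emph{Proc. London Math. Soc.} 51 (1985), 113--126.
\bibitem{HHJL} Z. Hao, Y. Huang, O. Jenkinson, Z. Li, Joint typical periodic optimization, arXiv:2502.12269.
\bibitem{HKL} Z. Hao, I. Koval, Z. Li, Prevalence of the periodicity of maximizing measures, arXiv:2611.34744.
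\bibitem{HJXZ} W. Huang, O. Jenkinson, L. Xu, Y. Zhang, Beta-shifts without typical periodic optimization, arXiv:2610.03619.
\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, Ergodic optimization theory for a class of typical maps, arXiv:1904.01915.
\bibitem{HO} B. R. Hunt, E. Ott, Optimal periodic orbits of chaotic systems, \emph{Phys. Rev. Lett.} 76 (1996), 2254--2257.
\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.
\bibitem{Mo} I. D. Morris, Maximizing measures of generic H\"older functions have zero entropy, \emph{Nonlinearity} 21 (2008), 993--1000.
\bibitem{STY} X. Su, P. Thieullen, W. Yu, Lipschitz sub-actions for locally maximal hyperbolic sets of a $C^1$ maps, arXiv:2107.08776.
\bibitem{YH} G. Yuan, B. R. Hunt, Optimal orbits of hyperbolic systems, \emph{Nonlinearity} 12 (1999), 1207--1224.
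\end{thebibliography}

\end{document}
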